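\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{clm}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\OC}{\mathrm{OBDD}(\wedge)}
\newcommand{\OCR}{\mathrm{OBDD}(\wedge,\mathrm{reordering})}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\rs}[1]{{\upharpoonright}_{#1}}

\title{Conjoining OBDDs beats resolution,\\ but only quasi-polynomially}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The proof system $\OC$ refutes a CNF formula by conjoining its clauses,
represented as ordered binary decision diagrams, until the constant $0$
appears. Groote and Zantema asked in 2003 whether some CNF formulas have
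polynomial-size refutations of this kind and yet need exponentially long
resolution refutations. Buss, Itsykson, Knop and Sokolov obtained a
quasi-polynomial gap in 2018. We show that the answer to the question is no:
a CNF formula with an $\OC$ refutation of size $s$ has a resolution refutation
of length $s^{O(\log^2 s)}$. This holds for dag-like refutations, for every
variable order, and for clauses of any width.

We prove two further simulations.
(i)~For clauses of constant width, a quasi-polynomial simulation holds even if
the variable order may change during the refutation, and even if the diagrams
are replaced by structured DNNFs.
(ii)~On $k$-CNF formulas, $\Res(k)$ simulates $\OC$ with polynomial overhead.
In particular, bounded-depth Frege simulates $\OC$.
\end{abstract}

\section{Introduction}

There are two classical ways of showing that a CNF formula is unsatisfiable.
The first is to search through assignments, as DPLL and clause-learning solvers
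do. The reasoning of these solvers is captured by resolution. The second is to
compute a canonical representation of the formula and see that it is the
constant $0$. The usual representation is the ordered binary decision diagram
(OBDD) \cite{Bry86}. It is built bottom-up, starting from the clauses and
conjoining two diagrams at a time. It is natural to ask how much better than
search this second method can be.

Groote and Zantema \cite{GZ03} showed that it can be exponentially better.
However, their examples are nested biconditionals. The OBDD computation works on
the formula as given, while resolution has to work on a CNF encoding of it. They
left open the comparison on equal terms:
\begin{quote}
\emph{Is there a family of unsatisfiable CNF formulas that has polynomial-size
OBDD refutations, but only exponentially long resolution refutations?}
\end{quote}

Atserias, Kolaitis and Vardi \cite{AKV04} turned OBDD computations into a family
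of proof systems. The basic member is $\OC$, whose only rule is conjunction. The
computations in the question are its tree-like refutations. If projection or
weakening of diagrams is added, one can carry out Gaussian elimination, and this
gives an exponential advantage over resolution \cite{AKV04}. With conjunction
alone, the usual candidates give no such advantage. Pigeonhole and Tseitin
formulas are hard, even when the order can be changed \cite{TSZ09,IKRS20}.
Tseitin formulas remain hard when OBDDs are replaced by structured DNNFs
\cite{dCM22}. Proof systems based on such circuits have recently been studied in
\cite{MB26}.

As for upper bounds on the power of $\OC$, it is simulated by extended resolution
\cite{SB06,Pel08}. A polynomial simulation by resolution itself was claimed in
the preprint \cite{Tve17}, but no such simulation exists for $\OC$. Buss,
Itsykson, Knop and Sokolov \cite{BIKS18} constructed CNF formulas that have
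polynomial-size $\OC$ refutations and require superpolynomial resolution length.
Their lower bound is quasi-polynomial, so it answers the question only in part.
To our knowledge, it has remained open where between quasi-polynomial and
exponential the true gap lies.

In this paper we answer the question of Groote and Zantema in the negative.
Every $\OC$ refutation of size $s$, tree-like or not, can be replaced by a
resolution refutation of length $s^{O(\log^2 s)}$; see Theorem~\ref{thm:main}.
Together with \cite{BIKS18}, this shows that the largest advantage of $\OC$ over
resolution is quasi-polynomial.

The main idea has a parallel in the work of Mahajan and Sood \cite{MS24} on Merge
Resolution, a proof system for quantified Boolean formulas whose lines also carry
branching programs. Short refutations in that system depend on programs with
different origins being the same. Mahajan and Sood show that deleting literals
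from the axioms (making ``holes'') can spoil these matches, and that adding
suitable clauses can create them. They apply this to specific formulas to obtain
separations. Similar effects arise for arbitrary formulas in our simulation. To recurse
on half of the variables, we delete from each clause either its left half or its
right half. An OBDD is small because many partial assignments leave the same
subfunction, and the holes spoil these coincidences. We show that they can always
be restored by adding a few clauses, each of which is obtained from a smaller
instance of the same problem; see Lemma~\ref{lem:repair}. The half to be kept is
chosen by a majority vote among rectangles. That step is a version of the halving
arguments used in communication complexity \cite{AUY83} and in learning theory
\cite{Lit88}.

We then look at how robust the simulation is. Lemma~\ref{lem:repair} needs a
single order and deterministic diagrams. For clauses of constant width $k$, a
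different argument needs neither. It covers OBDDs with reordering, as well as
sentential decision diagrams (SDDs) and structured DNNFs with restructuring, and
it gives resolution refutations of polylogarithmic width; see
Theorem~\ref{thm:structured}. We do not know whether reordering can be handled
for clauses of unbounded width. Finally, the overhead for $\OC$ becomes
polynomial if resolution is allowed to work with DNFs; see
Theorem~\ref{thm:resk}. Table~\ref{tab:results} lists the three simulations.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\hline
System simulated & Formulas & Simulated by & Length\\
\hline
$\OC$ & all CNFs & resolution & $s^{O(\log^2 s)}$\\
structured DNNFs, with restructuring & $k$-CNFs, $k$ fixed & resolution
  & $n^{O(\log^k (ns))}$\\
$\OC$ & $k$-CNFs, any $k$ & $\Res(k)$ & $s^{O(1)}$\\
\hline
\end{tabular}
\caption{Cost of simulating a refutation of size $s$ of a formula on $n$
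variables. In the systems simulated, conjunction is the only rule that changes
the function represented.}
\label{tab:results}
\end{table}

\section{Preliminaries}

Logarithms are to base $2$, except for $\ln$. A clause is a set of literals, read
as their disjunction, and its width is its cardinality. We write $C\vee D$ for
$C\cup D$, and $\Box$ for the empty clause. A clause is tautological if it
contains a literal and its negation. A CNF formula is a set of non-tautological
clauses. We use the same symbol for a formula and the function it computes, and
we identify a function with its set of satisfying assignments. Implication is
denoted by $\models$.

For a partial assignment $\rho$, the formula $F\rs{\rho}$ is obtained by removing
the clauses that $\rho$ satisfies and deleting the falsified literals from the
others. For a non-tautological clause $D$, let $\neg D$ be the smallest partial
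assignment that falsifies $D$.

Let $(A,B)$ be a partition of the variables. The \emph{halves} $C^A$ and $C^B$ of
a clause $C$ consist of its literals over $A$ and over $B$. Either may be empty.
A \emph{rectangle} is a set $X\times Y$ with $X\subseteq\{0,1\}^A$ and
$Y\subseteq\{0,1\}^B$.

\begin{fact}\label{fact:rect}
A rectangle that implies $C$ implies $C^A$ or implies $C^B$.
\end{fact}
\begin{proof}
Otherwise some $\alpha\in X$ falsifies $C^A$ and some $\beta\in Y$ falsifies
$C^B$. Then $(\alpha,\beta)$ lies in the rectangle and falsifies $C$.
\end{proof}

\subsection{Resolution}

If $x\in C$ and $\overline{x}\in D$, the resolvent of $C$ and $D$ on $x$ is
$(C\setminus\{x\})\vee(D\setminus\{\overline{x}\})$. A \emph{resolution
derivation} from $F$ is a sequence of clauses, each of which is tautological, or
contains a clause of $F$, or contains an earlier clause, or contains a resolvent
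of two earlier clauses. It is a \emph{refutation} if it ends with $\Box$. Its
length is the number of clauses, and its width is the largest width of a clause.
As is well known, tautologies and weakenings can be removed from a refutation
without increasing its length or width.

\begin{fact}\label{fact:lift}
Suppose that $G\rs{\neg D}$ has a resolution refutation of length $\ell$, and let
$P\supseteq D$. Then $P$ can be derived in $\ell$ steps from the clauses
$C\vee P$ with $C\in G$, and hence also from $G$.
\end{fact}
\begin{proof}
Add $P$ to every clause of the refutation. The literals that $\neg D$ deletes
from a clause of $G$ all belong to $P$.
\end{proof}

\subsection{The OBDD conjunction system}

Fix an order $x_1,\dots,x_n$ of the variables. An OBDD is a deterministic
branching program in which the indices of the variables queried increase along
every path. Its size is its number of nodes, including the sinks.

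\begin{defi}[\cite{AKV04}]
An \emph{$\OC$ refutation} of $F$ is a sequence of OBDDs, all in the same order.
Each computes a clause of $F$ or the conjunction of two earlier OBDDs, and the
last computes $0$. The size of the refutation is the sum of the sizes of the
OBDDs.
\end{defi}

We use only one property of small OBDDs. The \emph{residuals} of a function $f$
at position $i$ are the functions $f\rs{\alpha}$, where $\alpha$ ranges over the
assignments to $x_1,\dots,x_i$. The \emph{breadth} of $f$ is the largest number
of distinct residuals at one position. Each residual is computed at some node of
an OBDD for $f$, so the breadth is at most the size of the OBDD. Variables on
which $f$ does not depend can be added to or removed from the order without
changing the breadth.

\begin{defi}
A \emph{construction} of a CNF formula $F$ is a sequence $F_1,\dots,F_\ell=F$ of
subsets of $F$, called \emph{lines}, each of which has at most one clause or is
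the union of two earlier lines. We call $F$ \emph{$(L,S)$-constructible}, in a
given order, if it has a construction with at most $L$ lines, all of breadth at
most $S$.
\end{defi}

\begin{exa}
Let $F=\{x\vee y,\ x\vee\overline{y},\ \overline{x}\vee y,\
\overline{x}\vee\overline{y}\}$. Start with its four clauses. The union of the
first two computes $x$, and the union of the last two computes $\overline{x}$.
The union of these two lines is $F$, which computes $0$. So $F$ is
$(7,2)$-constructible.
\end{exa}

\begin{lem}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item A formula with an $\OC$ refutation of size $s$ has an unsatisfiable,
$(s,s)$-constructible subset on at most $s$ variables.
\item If $F$ is $(L,S)$-constructible, then $F$ has at most $L$ clauses, and each
line of its construction is $(L,S)$-constructible.
\item If $F$ is $(L,S)$-constructible, then so is $F\rs{\rho}$ for every partial
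assignment $\rho$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), discard the OBDDs that are not used to derive the last one, and replace
each remaining OBDD by the set of clauses from which it was derived. Every
variable of these clauses labels a node in the refutation.

For (2), each clause of $F$ needs a line of its own. A line is constructed by the
earlier lines that are subsets of it.

For (3), restrict every line by $\rho$. This preserves unions. Given $\alpha$,
let $\alpha'$ be $\alpha$ changed to agree with $\rho$ where both are defined.
The residual of $F_j\rs{\rho}$ under $\alpha$ is obtained by applying the rest of
$\rho$ to the residual of $F_j$ under $\alpha'$. So the breadth does not increase.
\end{proof}

Part (3) is closure under restrictions. Merge Resolution lacks this property
\cite{MS24}; here it is available, and we use it repeatedly.

\section{Limits of OBDD conjunction}\label{sec:main}

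This section proves that the advantage of $\OC$ over resolution is at most
quasi-polynomial.

\begin{thm}\label{thm:main}
Every unsatisfiable $(L,S)$-constructible formula on $n\ge1$ variables has a
resolution refutation of length at most
\[
3\,(2L+1)^{(3\log S+5)\lceil\log n\rceil}.
\]
In particular, a CNF formula with an $\OC$ refutation of size $s$ has a resolution
refutation of length $s^{O(\log^2 s)}$.
\end{thm}

Fix $L$ and $S$. Let $R(n)$ be the least number such that every unsatisfiable
$(L,S)$-constructible formula on at most $n$ variables has a resolution refutation
of length at most $R(n)$. Clearly $R(1)\le3$. We will bound $R(n)$ in terms of
$R(\lceil n/2\rceil)$. For $n\ge2$, let $A$ be the first $\lceil n/2\rceil$
variables in the order, and let $B$ be the others. Halves and rectangles in this
section refer to this partition. We call $C^A$ the left half of $C$, and $C^B$ the
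right half.

\subsection{Repairing the holes}

Say that a formula $G$ \emph{splits} $F$ if $G$ contains at least one half of each
clause of $F$. If $F$ is unsatisfiable, then either the left halves in $G$ or the
right halves in $G$ are unsatisfiable, as they share no variables. We would like
to recurse on that side. The difficulty is that shortening clauses can ruin a
construction.

\begin{exa}\label{exa:holes}
Let $A$ consist of $x_1,\dots,x_m,y_1,\dots,y_m$ in this order, and let
$z,z'\in B$. Conjoin $z\vee z'$ with $z\vee\overline{z'}$, and then add the
clauses $x_i\vee y_i\vee z$ one at a time. Every union computes $z$, so all lines
have breadth $2$. Now replace each $x_i\vee y_i\vee z$ by its left half
$x_i\vee y_i$. The $2^m$ assignments to $x_1,\dots,x_m$ used to leave the same
residual of the last line, and now they leave $2^m$ different ones.
\end{exa}

In this example the right half $z$ can be derived within $B$. Once it has been
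added, the troublesome left halves are not needed. The next lemma shows that a
repair of this kind always works.

\begin{lem}\label{lem:repair}
Let $F$ be an unsatisfiable $(L,S)$-constructible formula over $A\cup B$, and let
$G$ split $F$. Then $G$ has a resolution refutation of length at most
$(L+1)\,R(\lceil n/2\rceil)$.
\end{lem}
\begin{proof}
Let $F_1,\dots,F_\ell=F$ be the construction, and let
$\mathcal{B}=\{C^B\mid C\in F\}$. For $\alpha\in\{0,1\}^A$ we have
\begin{equation}\label{eq:restrict}
F_j\rs{\alpha}=\{C^B\mid C\in F_j,\ \alpha\text{ falsifies }C^A\}
\subseteq\mathcal{B}.
\end{equation}
By Lemma~\ref{lem:basic}, this is an $(L,S)$-constructible formula over $B$, and
so is each of its restrictions.

The refutation has two stages. In the first stage we derive further right halves.
Start with $H=G\cap\mathcal{B}$. As long as there are $j$, $\alpha\in\{0,1\}^A$
and $E\in\mathcal{B}\setminus H$ such that
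\[
F_j\rs{\alpha}\subseteq H\qquad\text{and}\qquad F_j\rs{\alpha}\models E,
\]
add $E$ to $H$. The formula $(F_j\rs{\alpha})\rs{\neg E}$ is unsatisfiable. So by
Fact~\ref{fact:lift}, $E$ can be derived from the clauses already in $H$ in at
most $R(\lceil n/2\rceil)$ steps. There are at most $|\mathcal{B}|\le L$
additions. From now on, $H$ denotes the final set.

In the second stage we use the left halves of the clauses whose right halves are
still missing. Define
\[
F'_j=\{C^A\mid C\in F_j,\ C^B\notin H\}.
\]
Since $G$ splits $F$, each $F'_j$ is a subset of $G$. Moreover,
$F'_1,\dots,F'_\ell$ is a construction of $F'_\ell$.

\begin{clm}\label{clm:breadth}
Each $F'_j$ has breadth at most $S$.
\end{clm}
\begin{proof}
For $\alpha\in\{0,1\}^A$, the following are equivalent:
\begin{enumerate}
\item[(a)] $\alpha$ satisfies $F'_j$;
\item[(b)] $F_j\rs{\alpha}\subseteq H$;
\item[(c)] every clause of $\mathcal{B}$ implied by $F_j\rs{\alpha}$ belongs to
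$H$.
\end{enumerate}
Indeed, (a) and (b) are equivalent by \eqref{eq:restrict}. Condition (b) implies
(c) because the first stage has ended. Condition (c) implies (b) because a formula
implies its own clauses.

Condition (c) depends only on the function computed by $F_j\rs{\alpha}$. Let
$\sigma$ and $\sigma'$ be assignments to the first $i\le|A|$ variables that leave
the same residual of $F_j$. For every assignment $\tau$ to the rest of $A$, the
formulas $F_j\rs{\sigma\tau}$ and $F_j\rs{\sigma'\tau}$ compute the same function.
Hence $\sigma\tau$ satisfies $F'_j$ if and only if $\sigma'\tau$ does. So $\sigma$
and $\sigma'$ leave the same residual of $F'_j$, which proves the claim.
\end{proof}

If $F'_\ell$ is unsatisfiable, then by Claim~\ref{clm:breadth} it is an
unsatisfiable $(L,S)$-constructible formula over $A$, and it is contained in $G$.
Otherwise some $\alpha$ satisfies $F'_\ell$. Then $F\rs{\alpha}$ is an
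unsatisfiable $(L,S)$-constructible formula over $B$, and by (b) it is contained
in $H$. In both cases, at most $R(\lceil n/2\rceil)$ further steps give $\Box$.
\end{proof}

\subsection{Choosing the halves}

A half of an axiom need not be easy to derive. We therefore derive halves together
with a side clause. The side clause records the earlier choices of halves that
turned out to be wrong. Choosing by majority keeps the number of wrong choices
logarithmic.

\begin{lem}\label{lem:vote}
For $n\ge2$, we have $R(n)\le(2L+1)^{3\log S+5}\,R(\lceil n/2\rceil)$.
\end{lem}
\begin{proof}
Let $F$ be an unsatisfiable formula over $A\cup B$, and let $F_1,\dots,F_\ell$
witness that it is $(L,S)$-constructible. Put $t=\lfloor\log S\rfloor+1$. Call a
clause \emph{simple} if it is a union of at most $t$ halves of clauses of $F$. A
simple clause may be wide, but there are at most $N=(2L+1)^t$ simple clauses.

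For $j=1,\dots,\ell$ in turn, we derive from $F$ all simple clauses implied by
$F_j$. Since $\Box$ is simple and $F_\ell\models\Box$, this gives a refutation.

Let $D$ be a simple clause implied by $F_j$. If $D$ is tautological, or if $F_j$
has at most one clause, then one step suffices. So suppose that $D$ is not
tautological and that $F_j=F_a\cup F_b$ with $a,b<j$.

For each residual $\varphi$ of $F_a$ at position $|A|$, form the rectangle
\[
\{\alpha\mid F_a\rs{\alpha}\text{ computes }\varphi\}\times
\{\beta\mid\varphi(\beta)=1\}.
\]
There are at most $S$ of these rectangles, and their union is the set of
assignments satisfying $F_a$. For a clause $P$, let $m_a(P)$ be the number of them
that do not imply $P$. Thus $m_a(P)=0$ if and only if $F_a\models P$. Call $P$
\emph{$a$-admissible} if, for some $r\le t$, it is a union of $r$ halves of
clauses of $F$ and $m_a(P)\le S/2^r$. Define $m_b$ and $b$-admissibility in the
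same way. The empty clause is admissible in both senses, with $r=0$.

We derive $D\vee P\vee Q$ for all $a$-admissible $P$ and all $b$-admissible $Q$,
in increasing order of $m_a(P)+m_b(Q)$. The case $P=Q=\Box$ gives $D$.

If $m_a(P)=0$, then $P$ is a simple clause implied by $F_a$. It has already been
derived, and one weakening step suffices. The case $m_b(Q)=0$ is the same.

Now suppose that both numbers are positive, and let $C\in F_a$. Each of the
$m_a(P)$ rectangles that do not imply $P$ implies $C$. By Fact~\ref{fact:rect},
one of the two halves of $C$, call it $h(C)$, is implied by at least $m_a(P)/2$ of
them. Hence
\[
m_a(P\vee h(C))\le m_a(P)/2.
\]
Let $r$ witness that $P$ is $a$-admissible. Then $1\le m_a(P)\le S/2^r$, so
$r\le t-1$. Therefore $P\vee h(C)$ is $a$-admissible, and
$D\vee P\vee Q\vee h(C)$ has already been derived. For $C\in F_b\setminus F_a$,
the same argument with $Q$ and $m_b$ gives a half $h(C)$ such that
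$D\vee P\vee Q\vee h(C)$ has already been derived.

The formula $G=\{h(C)\mid C\in F_j\}$ splits $F_j$. If $\neg D$ does not satisfy a
clause, it does not satisfy its halves either. So $G\rs{\neg D}$ splits
$F_j\rs{\neg D}$. The latter formula is unsatisfiable, and it is
$(L,S)$-constructible by Lemma~\ref{lem:basic}. By Lemma~\ref{lem:repair},
$G\rs{\neg D}$ has a refutation of length at most $(L+1)R(\lceil n/2\rceil)$. By
Fact~\ref{fact:lift}, the same number of steps derives $D\vee P\vee Q$ from the
clauses $D\vee P\vee Q\vee h(C)$.

There are at most $LN^3$ tuples $(j,D,P,Q)$. The total length is therefore at most
\[
L(L+1)N^3R(\lceil n/2\rceil)\le(2L+1)^{3t+2}R(\lceil n/2\rceil),
\]
and $3t+2\le3\log S+5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:vote} $\lceil\log n\rceil$ times, and use $R(1)\le3$. The
statement about $\OC$ follows from Lemma~\ref{lem:basic}(1).
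\end{proof}

The theorem also transfers resolution lower bounds to $\OC$, for all variable
orders at once.

\begin{cor}\label{cor:transfer}
If every resolution refutation of $F$ has length at least $2^\kappa$, then every
$\OC$ refutation of $F$ has size $2^{\Omega(\kappa^{1/3})}$. Hence a family of CNF
formulas that needs resolution length $2^{n^{\Omega(1)}}$ also needs $\OC$ size
$2^{n^{\Omega(1)}}$.
\end{cor}

For example, the functional pigeonhole principle with $n$ holes and any larger
number of pigeons needs resolution length $2^{\Omega(n^{1/3})}$ \cite{Raz03}. So
it needs $\OC$ size $2^{\Omega(n^{1/9})}$.

\begin{rem}
Weakening the axioms makes Merge Resolution exponentially stronger \cite{MS24}.
Theorem~\ref{thm:main} remains true if $\OC$ may start from weakenings of the
clauses of $F$, since resolution can derive these. It fails if derived diagrams
may be weakened \cite{AKV04}. A line then need not be a conjunction of a few
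clauses, and there are no halves to vote on.
\end{rem}

\section{Reordering, and a polynomial simulation}

\subsection{Reordering and structured circuits}

The system $\OCR$ \cite{IKRS20} may replace an OBDD by an equivalent one in
another order. The two premises of a conjunction must still have the same order.
Bottom-up knowledge compilers work in the same way with more general circuits, in
which a tree takes the place of the order \cite{dCM22,MB26}. We treat all of these
systems together.

\begin{defi}
A \emph{v-tree} is a rooted binary tree $T$ whose leaves are the variables. A
\emph{$T$-automaton} of breadth $S$ has at most $S$ states at each node of $T$. It
specifies the allowed states at each leaf for each value of its variable, the
allowed triples of states at each internal node and its two children, and the
allowed states at the root. It accepts an assignment if one state can be chosen at
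every node so that all these conditions hold.

A \emph{structured refutation} of $F$ of breadth $S$ is a construction of an
unsatisfiable subset of $F$ with the following property. For each step
$F_j=F_a\cup F_b$ there is a v-tree $T$, which may depend on $j$, such that $F_a$
and $F_b$ are both computed by $T$-automata of breadth $S$.
\end{defi}

An OBDD of size $s$ gives an automaton of breadth $\max(s,2)$. The v-tree is the
one whose internal nodes cover the initial segments of the order, and the states
at these nodes are the residuals. More generally, a structured DNNF of size $s$ on
$n$ variables, and in particular an SDD, gives an automaton on the same v-tree
whose breadth is polynomial in $s$ and $n$; see \cite{CM19,AAC24}. So a refutation
of size $s$ in any of the systems above gives a structured refutation of breadth
$(ns)^{O(1)}$.

\begin{thm}\label{thm:structured}
Fix $k\ge2$, and let $n,S\ge2$. Every $k$-CNF formula $F$ on $n$ variables with a
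structured refutation of breadth $S$ has a resolution refutation of width
$O(\log^k(nS))$, and hence one of length $n^{O(\log^k(nS))}$.
\end{thm}

The proof again splits clauses by voting. We can no longer repair the
construction, because its earlier lines may use unrelated v-trees. Instead, we
remember the voters that supported each part of a clause, and consult them again
when that part has to be split. This is affordable because a clause is split at
most $k-1$ times.

We first fix the parameters. Let $\lambda=1+\ln S$ and
$d=\lceil\log_{3/2}n\rceil$. For $1\le r\le k$, let $\theta_r=4^{r-k}$. Put
\[
w_1=1,\qquad w_r=\frac{2\lambda}{\theta_{r-1}}\,w_{r-1}\quad(2\le r\le k),\qquad
W=1+w_k+2\sum_{r=2}^k d^{\,k-r+1}w_r .
\]
Then $r\le w_r=O(\lambda^{r-1})$, and $W=O(\log^k(nS))$.

Call a clause \emph{available} if it is tautological or contains a clause that has
a derivation from $F$ of width at most $W$. Supersets of available clauses are
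available. If $|P|\le W-1$ and both $P\vee x$ and $P\vee\overline{x}$ are
available, then so is $P$.

\begin{defi}
Fix a v-tree $T$, and let $P$ be a clause. A \emph{committee of rank $r$ for $P$}
is a probability distribution $\mu$ on $T$-automata of breadth $S$ such that
$P\vee E$ is available for every clause $E$ with
\[
|E|\le w_r\qquad\text{and}\qquad\Pr_{g\sim\mu}[g\models E]\ge\theta_r/2 .
\]
The committee \emph{supports} a clause $C$ if $|C|\le r$ and
$\Pr_{g\sim\mu}[g\models C]\ge\theta_r$.
\end{defi}

A committee for $P$ is also a committee for every superset of $P$. If it supports
$C$, then $P\vee C$ is available.

\begin{lem}\label{lem:committee}
Let $v$ be a node of $T$. Let $A$ be the set of variables below $v$, and let $B$
be its complement. Suppose that $P$ is not available, and let $\mu_1,\dots,\mu_m$
be committees for $P$ of ranks $r_1,\dots,r_m\ge2$. Then there are a clause
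$P'\supseteq P$ and distributions $\mu'_1,\dots,\mu'_m$ such that:
\begin{enumerate}
\item $P'$ is not available, and $|P'|\le|P|+\sum_i w_{r_i}$;
\item $\mu'_i$ is a committee of rank $r_i-1$ for $P'$;
\item if $\mu_i$ supports $C$, and $C^A$ and $C^B$ are both non-empty, then
$\mu'_i$ supports $C^A$ or $C^B$.
\end{enumerate}
\end{lem}
\begin{proof}
The \emph{pieces} of an automaton $g$ are the at most $S$ automata obtained by
deleting all but one of its states at $v$. Their disjunction is $g$. Each piece
accepts a rectangle, since two accepting runs with the same state at $v$ can be
spliced there.

We maintain clauses $Q_1,\dots,Q_m$, initially empty, and set
$P'=P\vee Q_1\vee\dots\vee Q_m$. Call a piece \emph{$i$-alive} if it does not
imply $Q_i$. The current $Q_i$ determines $\mu'_i$ as follows: draw
$g\sim\mu_i$, and output a uniformly random $i$-alive piece of $g$. If there is
none, output an automaton for the constant $1$.

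As long as (2) fails for some $i$, do the following, where $r=r_i$. Choose a
clause $E$ such that $|E|\le w_{r-1}$, the $\mu'_i$-probability of implying $E$ is
at least $\theta_{r-1}/2$, and $P'\vee E$ is not available. Replace $Q_i$ by
$Q_i\vee E$. The new $P'$ is again not available. Note that $E$ is not
tautological, so the constant $1$ does not imply it.

To bound the number of replacements for a given $i$, give $g$ the potential
$1+\ln q$ if it has $q\ge1$ pieces that are $i$-alive, and $0$ if it has none.
Suppose that a fraction $p$ of these $q\ge1$ pieces imply $E$. Then at most
$(1-p)q$ remain $i$-alive. If some remain, the potential drops by at least
$-\ln(1-p)\ge p$. If none remain, it drops by at least $1\ge p$. So each
replacement lowers the expected potential under $\mu_i$ by at least
$\theta_{r-1}/2$. This expectation lies between $0$ and $\lambda$. Hence $Q_i$ is
replaced at most $2\lambda/\theta_{r-1}$ times, and $|Q_i|\le w_r$. The process
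therefore ends, and then (1) and (2) hold.

For (3), note that $P\vee Q_i\subseteq P'$ is not available. Since $\mu_i$ is a
committee for $P$, we get $\Pr_{g\sim\mu_i}[g\models Q_i]<\theta_r/2$. So with
probability at least $\theta_r/2$, the automaton $g$ implies $C$ and has an
$i$-alive piece. In that event the piece that is output implies $C^A$ or $C^B$, by
Fact~\ref{fact:rect}. Thus one of the two halves is implied with
$\mu'_i$-probability at least $\theta_r/4=\theta_{r-1}$. It has at most $r-1$
literals, because the other half is non-empty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structured}]
We show by induction on $j$ that every clause $D$ with $|D|\le w_k$ and
$F_j\models D$ is available. For the last line and $D=\Box$, this gives the width
bound. The length bound follows by counting the clauses of width at most $W$.

The statement is clear if $F_j$ has at most one clause. Let $F_j=F_a\cup F_b$, and
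let $T$ be the v-tree for this step. Suppose that $D$ is not available. We
maintain
\begin{itemize}
\item a set $I$ of variables, and an unsatisfiable formula $G$ over $I$;
\item a clause $P\supseteq D$ that is not available;
\item a list of committees for $P$, such that every clause of $G$ is supported by
one of them or is the negation of a literal of $D$.
\end{itemize}
Initially $I$ contains all the variables, $P=D$, and $G$ consists of $F_j$ and the
negations of the literals of $D$, as unit clauses. The list has two committees of
rank $k$, concentrated on the automata for $F_a$ and for $F_b$. They are
committees by the induction hypothesis.

While $|I|\ge2$, perform the following round. Choose a node $v$ that has between
$|I|/3$ and $2|I|/3$ variables of $I$ below it. Such a node is found by descending
from the root, always to a child with the most variables of $I$. Apply
Lemma~\ref{lem:committee} to all listed committees of rank at least $2$. Replace
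$P$ by $P'$, and append the new committees to the list. A clause of $G$ with
variables on both sides of $v$ has width at least $2$, so it is supported by a
committee of rank at least $2$. Replace it by a half supported by the
corresponding new committee. The resulting formula is still unsatisfiable, and it
is the union of a formula over $I\cap A$ and a formula over $I\cap B$. One of the
two is unsatisfiable. Take it as the new $G$, and its side as the new $I$.

After at most $d$ rounds, $I$ is a single variable $x$. After $i$ rounds, the list
has $2\binom{i}{k-r}\le2d^{\,k-r}$ committees of rank $r$. So at the end
\[
|P|\le w_k+d\sum_{r=2}^k2d^{\,k-r}w_r=W-1 .
\]
For each $C\in G$, the clause $P\vee C$ is available, because $C$ is supported or
$P\vee C$ is tautological. As $G$ is unsatisfiable, it contains $\Box$, or both
$x$ and $\overline{x}$. Either way $P$ is available, a contradiction.
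\end{proof}

\begin{cor}
Fix $k$. Let $F$ be a $k$-CNF formula on $n$ variables that needs resolution width
$w$. Then $F$ needs size $2^{\Omega(w^{1/k})}/n$ in $\OCR$, and in the
corresponding systems for SDDs and structured DNNFs.
\end{cor}

\subsection{Simulation by DNF resolution}

We return to a fixed order. The overhead in Theorem~\ref{thm:main} cannot be made
polynomial \cite{BIKS18}. We now show that it can if a line of the simulating
proof may mention a whole residual formula. The use of residual formulas as lemmas
is familiar from formula caching \cite{BIPS10}.

The lines of $\Res(k)$ \cite{Kra01} are DNFs whose terms have at most $k$
literals. The system has the axioms $x\vee\overline{x}$, weakening,
$\wedge$-introduction, and the cut rule. The cut rule derives $\Phi\vee\Psi$ from
$\Phi\vee l_1\vee\dots\vee l_r$ and
$\Psi\vee(\overline{l_1}\wedge\dots\wedge\overline{l_r})$. For convenience we
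admit any line containing the empty term as an axiom. Such lines can be removed,
because a cut on the empty term is a weakening of its other premise.

\begin{thm}\label{thm:resk}
A $k$-CNF formula with an $\OC$ refutation of size $s$ has a $\Res(k)$ refutation
of size $s^{O(1)}$, where the exponent does not depend on $k$. In particular,
bounded-depth Frege simulates $\OC$ with polynomial overhead.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:basic}(1), we may assume that the formula $F$ has $n\le s$
variables and a construction $F_1,\dots,F_\ell$ with $\ell\le s$, all of whose
lines have breadth at most $s$.

For a set $\Gamma$ of clauses of width at most $k$ and a clause $E$, write
$\Gamma\Rightarrow E$ for the DNF
$E\vee\bigvee_{C\in\Gamma}\bigwedge_{l\in C}\overline{l}$. We use two derived
rules.
\begin{enumerate}
\item[(i)] If $E$ contains a clause of $\Gamma$, then $\Gamma\Rightarrow E$ has a
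derivation with $O(n)$ lines.
\item[(ii)] From $\Delta\Rightarrow E$ and the lines $\Gamma\Rightarrow C\vee E'$
for all $C\in\Delta$, we obtain $\Gamma\Rightarrow E\vee E'$ by at most
$|\Delta|$ cuts and a weakening.
\end{enumerate}

Let $C^{>i}$ be the part of a clause $C$ over $x_{i+1},\dots,x_n$. For a function
$\varphi$ of these variables, let
\[
\Gamma_i(\varphi)=\{C^{>i}\mid C\in F\cup\{\Box\},\ \varphi\models C^{>i}\}.
\]
For $i<n$ and $c\in\{0,1\}$, let $\varphi_c$ be $\varphi$ with $x_{i+1}$ set to
$c$, and let $l_c$ be the literal that this setting falsifies. By induction on $j$,
we derive every clause of $\Gamma_0(F_j)$, and also the lines
\begin{equation}\tag{$T_j$}
\Gamma_i(\varphi)\Rightarrow l_c\vee E
\end{equation}
for all $i<n$, all residuals $\varphi$ of $F_j$ at position $i$, both values of
$c$, and all $E\in\Gamma_{i+1}(\varphi_c)$. Since $\Box\in\Gamma_0(F_\ell)$, this
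gives a refutation.

If $F_j$ is empty, there is nothing to derive. Let $F_j=\{C\}$. Every clause of
$\Gamma_0(F_j)$ contains $C$. If $\varphi_c=1$, then $\Gamma_{i+1}(\varphi_c)$ is
empty. Otherwise $\varphi$ is $C^{>i}$ and $\varphi_c$ is $C^{>i+1}$. Then
$C^{>i}\subseteq l_c\vee E$, and rule (i) applies.

Now let $F_j=F_a\cup F_b$. Let $(\varphi,\psi)$ range over the pairs of residuals
of $F_a$ and $F_b$ at position $i$. By downward induction on $i$, we derive
\begin{align}
\Gamma_i(\varphi)\cup\Gamma_i(\psi)&\Rightarrow E
&&\text{for }E\in\Gamma_i(\varphi\wedge\psi),\tag{$U_i$}\\
\Gamma_i(\varphi)\cup\Gamma_i(\psi)&\Rightarrow l_c\vee E
&&\text{for }i<n\text{ and }E\in\Gamma_{i+1}(\varphi_c\wedge\psi_c).\tag{$V_i$}
\end{align}
At $i=n$, the functions are constants and $E=\Box$. So one of $\varphi,\psi$ is
$0$, and rule (i) gives $(U_n)$. For $i<n$, rule (ii) gives $(V_i)$ from
$(U_{i+1})$, $(T_a)$ and $(T_b)$. To obtain $(U_i)$, consider
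$E\in\Gamma_i(\varphi\wedge\psi)$. If $E$ contains some $l_c$, then
$E\setminus\{l_c\}\in\Gamma_{i+1}(\varphi_c\wedge\psi_c)$, and the required line
is an instance of $(V_i)$. Otherwise $E\in\Gamma_{i+1}(\varphi_c\wedge\psi_c)$ for
both values of $c$, and we cut two instances of $(V_i)$ on $x_{i+1}$.

Every residual of $F_j$ has the form $\varphi\wedge\psi$, and
$\Gamma_i(\varphi)\cup\Gamma_i(\psi)\subseteq\Gamma_i(\varphi\wedge\psi)$. So
$(T_j)$ follows from the lines $(V_i)$ by weakening. The clauses of
$\Gamma_0(F_j)$ follow by rule (ii) from $(U_0)$ and the clauses of
$\Gamma_0(F_a)\cup\Gamma_0(F_b)$.

There are $O(s)$ choices for each of $j$, $i$, $\varphi$, $\psi$ and $E$. Each
choice costs $O(s)$ inferences, on lines of size $O(s^2)$.
\end{proof}

\section{Conclusion and future work}

Groote and Zantema asked whether conjoining OBDDs can refute in polynomial size
a CNF family that is exponentially hard for resolution. We have shown that it
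cannot. The quasi-polynomial advantage found in \cite{BIKS18} is the largest
possible, up to the power of the logarithm in the exponent. For clauses of constant
width, reordering and structured circuits do not change this. On such formulas, an
exponential advantage needs a rule that discards information, such as projection
or weakening.

Two questions remain. The first is whether the exponent $\log^2s$ in
Theorem~\ref{thm:main} can be lowered to $\log s$. The second, which we find more
interesting, is whether resolution quasi-polynomially simulates $\OCR$ on formulas
with wide clauses. Neither of our arguments covers this case:
Lemma~\ref{lem:repair} needs one order for the whole refutation, and the bound in
Theorem~\ref{thm:structured} deteriorates quickly as $k$ grows.

\end{document}
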